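\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Slice and non-slice 2-links in simply-connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed simply-connected 4-manifold contains a non-slice link of nullhomologous locally flat 2-spheres if and only if its intersection form is indefinite. The smooth answer is different: every smooth link of nullhomologous 2-spheres in the K3 surface is slice. In each indefinite simply-connected 4-manifold with $b^+>1$ and a nonzero Seiberg--Witten invariant, infinitely many concordance classes of nullhomologous 2-links contain no smooth link.
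\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, oriented, simply-connected 4-manifold. A \emph{2-link} in $X$ is a finite ordered collection of disjoint, oriented, locally flat 2-spheres. It is \emph{nullhomologous} if each component is. Two 2-links are \emph{concordant} if they cobound disjoint locally flat copies of $S^2\times[0,1]$ in $X\times[0,1]$, and a 2-link is \emph{slice} if it is concordant to the unlink. Smooth links which are concordant are smoothly concordant \cite{DP}.

For one component there is no obstruction to slicing. This is due to Kervaire \cite{Ker} in $S^4$ and to Sunukjian in general.

\begin{theorem}[\cite{Sun}]
Every nullhomologous 2-knot in $X$ is slice.
\end{theorem}

Miller and Stees recently used Milnor invariants to show that links behave differently.

\begin{theorem}[\cite{MS}]
There are infinitely many pairwise non-concordant smooth nullhomologous 2-component 2-links in $S^2\times S^2$.
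\end{theorem}

\noindent They point out that their method works in other 4-manifolds, but only when $H_2\neq0$. This leads to the following question.

\begin{question}\label{q:main}
Which simply-connected 4-manifolds contain a non-slice nullhomologous 2-link? Which contain a smooth one?
\end{question}

We answer the first part completely. The zero form counts as definite.

\begin{theorem}\label{thm:top}
Let $X$ be a closed, oriented, simply-connected topological 4-manifold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $X$ is definite, then every nullhomologous 2-link in $X$ is slice.
\item If $X$ is indefinite, then $X$ contains nullhomologous 2-component 2-links $L_1,L_2,\dots$ which are non-slice and pairwise non-concordant.
\end{enumerate}
\end{theorem}

\noindent Part (1) includes the classical case $X=S^4$ studied in \cite{Coc}. Our main concern is how the answer varies with $X$, and especially with its smooth structure. In the smooth category, being indefinite is not enough.

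\begin{theorem}\label{thm:K3}
Let $X$ be a smooth 4-manifold homeomorphic to the K3 surface. Then every smooth nullhomologous 2-link in $X$ is smoothly slice.
\end{theorem}

\begin{theorem}\label{thm:SW}
Suppose $X$ is smooth and indefinite, with $b^+(X)>1$ and a nonzero Seiberg--Witten invariant. Then none of the links $L_k$ is concordant to a smooth link.
\end{theorem}

Thus, although a concordance between smooth 2-links can always be smoothed, a concordance class of nullhomologous 2-links need not have a smooth representative. Which classes do depends on the smooth structure. For example, the $L_k$ can be chosen smooth in $3\CP^2\#20\overline{\CP}{}^2$, while no link concordant to one of them is smooth in the homeomorphic manifold $K3\#\overline{\CP}{}^2$.

The positive results rest on the fact that the obstruction used by Miller and Stees is the only one.

\begin{theorem}\label{thm:complete}
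A nullhomologous 2-link in $X$ is slice if and only if its Milnor invariants vanish.
\end{theorem}

Section~\ref{sec:background} contains background. In Section~\ref{sec:covers} we surger $X$ along a link and show that a nonzero Milnor invariant forces some covers of the result to have abnormally small $b^+$. We then use gauge theory to rule out such covers. In Section~\ref{sec:slicing} we slice links with vanishing Milnor invariants. In Section~\ref{sec:proofs} we construct the $L_k$, prove the four theorems, and describe what remains of Question~\ref{q:main}.

\subsection*{Notation}
We write $\nu Y$ for a tubular neighborhood of a submanifold $Y$ and $E_Y$ for its exterior. For a group $G$, the lower central series is $G=G_1\supset G_2\supset\cdots$, the pro-2 completion is $\widehat G$, and $I_G\subset\Z G$ is the augmentation ideal. We set $G^{(0)}=G$ and let $G^{(i+1)}$ be the subgroup generated by the squares in $G^{(i)}$. The free group on $x_1,\dots,x_m$ is $F$, and $\Z_2$ denotes the 2-adic integers.

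\subsection*{Tool use}
This paper was written by an AI system. No proof relies on computer calculation.

\section{Background}\label{sec:background}

\subsection{Background on concordance of 2-links}\label{subsec:surgery}

We freely use topological transversality, normal bundles and surgery as in \cite{KS,FQ}. A 2-link is slice exactly when it bounds disjoint locally flat 3-balls in $X\times[0,1]$. In one direction we cap off the unlink, and in the other we tube the balls to the far end along arcs.

Let $L$ be a nullhomologous 2-link with $m$ components. Attach 3-handles to $X\times[0,1]$ along $L$ to get a cobordism $Y_L$ from $X$ to a closed 4-manifold $M_L$. The \emph{link group} $G=\pi_1(E_L)=\pi_1(M_L)$ is normally generated by $m$ meridians, which form a basis of $H_1(M_L)\cong\Z^m$. Upside down, $Y_L$ consists of 2-handles attached to $M_L$ along these meridians, and the cocores are disjoint 3-balls bounded by $L$. It follows that
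\[H_2(X)\xrightarrow{\cong}H_2(Y_L)\xleftarrow{\cong}H_2(M_L),\]
that $b^\pm(M_L)=b^\pm(X)$, and that $M_L$ is spin if $X$ is.

\subsection{Background on Milnor invariants}\label{subsec:Milnor}

A choice of meridians gives a homomorphism $F\to G$. It is onto on $H_1$, hence on all nilpotent quotients and on pro-2 completions.

\begin{definition}
The \emph{Milnor invariants of $L$ vanish} if $F/F_n\to G/G_n$ is an isomorphism for every $n$.
\end{definition}

Since $F/F_n$ is Hopfian, this does not depend on the meridians. In the terminology of \cite{MS}, it says that $L$ has an $n$-basing relative to the unlink for every $n$. Since $F/F_n$ is residually a finite 2-group, the Milnor invariants vanish if and only if $\widehat F\to\widehat G$ is an isomorphism.

By Stallings' theorem \cite{Sta65}, a concordance induces compatible isomorphisms between the quotients $G/G_n$ of its two ends, taking meridians to conjugates of meridians; see \cite[Section 2.2]{MS}. It therefore also identifies the groups $\widehat G$. In particular, slice links have vanishing Milnor invariants.

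\subsection{Background on the monopole map}\label{subsec:monopole}

Let $N$ be a closed, connected, oriented 4-manifold. An epimorphism $\phi\colon\pi_1(N)\to\Z$ determines cyclic covers $N_n$ with deck group $C=\Z/n$. Suppose $N$ is smooth and has a spin$^c$ structure whose Dirac operator has complex index $a$. Pull back a metric and a reference connection from $N$, and restrict the monopole map of $N_n$ to the fiber over the corresponding point of the Picard torus. Finite-dimensional approximation \cite{Fur,BF,Szy} gives a pointed $S^1\times C$-map of representation spheres
\begin{equation}\label{eq:f}
f\colon(V_0\oplus W)^+\longrightarrow(V_1\oplus W\oplus H^+(N_n))^+
\end{equation}
with the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item The $V_i$ are complex, $S^1$ acts on them by scalars, and $V_0-V_1=a\,\C[C]$. The circle acts trivially on the real representations $W$ and $H^+(N_n)$, and $f|_{W^+}$ is the inclusion.
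\item For a spin structure with $\sigma(N)=-16k$, the map is $\Pin(2)\times C$-equivariant. Here $V_0-V_1=k\,\mathbb H\otimes_\R\R[C]$, and $j\in\Pin(2)$ acts by $-1$ on $W$ and $H^+(N_n)$.
\item Let $\gamma$ generate $C$ and let $\lambda^n=1$. On the fixed points of $(\lambda^{-1},\gamma)$, the map $f$ approximates the monopole map of $N$, with the reference connection twisted by a flat line bundle pulled back from $S^1$ by $\phi$. Up to stable homotopy this map is independent of $\lambda$.
\end{enumerate}
We may enlarge $W$ by suspending $f$, and enlarge $H^+(N_n)$ by composing $f$ with an inclusion.

\section{Milnor invariants and covering spaces}\label{sec:covers}

We first convert a nonzero Milnor invariant into a bound on $b^+$ in a tower of covers. We then prove two gauge-theoretic results which contradict such bounds. Covering spaces were combined with gauge theory in a related spirit by Bohr \cite{Boh} and by Friedl--Hambleton--Melvin--Teichner \cite{FHMT}.

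\subsection{Covers with small $b^+$}

Let $G$ be finitely presented and let $\phi\colon G\to\Z$ be onto. Write $r(G,\phi)$ for the rank of the Alexander module $H_1(G;\Q[t^{\pm1}])$. Then $b_1(G)\geq r(G,\phi)+1$. For $\omega\in S^1\setminus\{1\}$ we have $\dim H_1(G;\C_\omega)\geq r(G,\phi)$, with equality apart from finitely many \emph{exceptional} $\omega$. For $(N,\phi)$ as in Section~\ref{subsec:monopole}, put
\[\beta(N,\phi)=\tfrac12(\chi(N)+\sigma(N))+r(\pi_1(N),\phi).\]

\begin{lemma}\label{lem:beta}
We have $b^+(N_n)=n\beta(N,\phi)+O(1)$, so $\beta(N,\phi)\geq0$. If $N$ is smooth, then
\[H^+(N_n)\cong\beta(N,\phi)\,\R[C]\oplus\mathcal E_n,\]
where $\dim\mathcal E_n$ is bounded and $\mathcal E_n\otimes\C$ contains only trivial and exceptional characters.
\end{lemma}

\begin{proof}
The number $1-b_1+b^+=\frac12(\chi+\sigma)$ is multiplicative in finite covers, and $H_1(N_n;\C)=\bigoplus_{\omega^n=1}H_1(N;\C_\omega)$. This gives the first claim. In the smooth case $C$ acts freely, so the Lefschetz and $G$-signature theorems give $H^0-H^1+H^+=\frac12(\chi(N)+\sigma(N))\,\R[C]$. This gives the second.
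\end{proof}

\begin{proposition}\label{prop:deficit}
Suppose the nullhomologous 2-link $L\subset X$ has a nonzero Milnor invariant. Then $M_L$ has a connected cover $N$ of finite degree $d$, with an epimorphism $\phi\colon\pi_1(N)\to\Z$, such that
\[\beta(N,\phi)\leq(b^+(X)-1)\,d.\]
\end{proposition}

\begin{proof}
Let $G$ be the link group and $d_i=[G:G^{(i)}]$. As $\widehat G$ has $m$ generators, Schreier's formula shows that the $\Z_2$-module $H_1(G^{(i)})\otimes\Z_2$ is generated by $(m-1)d_i+1$ elements. Call $i$ \emph{full} if $b_1(G^{(i)})=(m-1)d_i+1$. In that case $H_1(G^{(i)})$ has no 2-torsion and $d_{i+1}=2^{(m-1)d_i+1}d_i$. If every $i$ were full, we would have $d_i=[F:F^{(i)}]$ for all $i$, and $\widehat F\to\widehat G$ would be an isomorphism. Since $0$ is full, there is thus an $i$ such that $0,\dots,i$ are full and $i+1$ is not. Put $d=d_i$.

Let $K_j$ be the kernel of $G^{(j)}\to H_1(G^{(j)};\Q)$. For $j\leq i$ the absence of 2-torsion gives $K_{j+1}\subset K_j\subset G^{(j+1)}$, so $K_j/K_{j+1}$ is free abelian of finite rank. Hence $\Gamma=G/K_i$ is poly-$\Z$, and $\Q\Gamma$ is a domain. The free abelian group $A=G^{(i)}/K_i$ is normal of index $d$ in $\Gamma$. Let $\Q(A)$ be the field of fractions of $\Q A$. Then $\mathcal K=\Q(A)\otimes_{\Q A}\Q\Gamma$ is a domain of dimension $d$ over $\Q(A)$, hence a division ring. By Shapiro's lemma $H_1(G^{(i)};\Q(A))=H_1(G;\mathcal K)$. Its dimension over $\Q(A)$ is therefore $\rho d$ for an \emph{integer} $\rho$.

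Suppose $\rho\geq m-1$. Specializing coefficients cannot decrease the dimension of homology, so each character of $A/2A=G^{(i)}/G^{(i+1)}$ gives a twisted first Betti number of at least $(m-1)d$. The trivial character gives $(m-1)d+1$. Summing over characters shows that $i+1$ is full, a contradiction. So $\rho\leq m-2$.

Choose an epimorphism $\phi\colon A\to\Z$ under which some nonzero minor of maximal size in the Alexander matrix of $G^{(i)}$ stays nonzero. Then $r(G^{(i)},\phi)=\rho d$. For the cover $N$ with group $G^{(i)}$ we obtain
\[\beta(N,\phi)\leq(1-m+b^+(X))\,d+(m-2)\,d=(b^+(X)-1)\,d.\qedhere\]
\end{proof}

\subsection{A $10/8$ inequality for infinite cyclic covers}

If $N$ is smooth and spin with $\sigma(N)=-16k<0$, then Furuta's theorem \cite{Fur} applied to the $N_n$ gives $\beta(N,\phi)\geq2k$. For K3 we need to exclude equality. We do so by adapting Bryan's method \cite{Bry} for actions of finite 2-groups.

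\begin{proposition}\label{prop:108}
Let $N$ be a closed, connected, smooth spin 4-manifold with $\sigma(N)=-16k<0$. Then $\beta(N,\phi)\geq2k+1$ for every epimorphism $\phi\colon\pi_1(N)\to\Z$.
\end{proposition}

\begin{proof}
Suppose $\beta(N,\phi)\leq2k$. Fix $e$ with $\dim\mathcal E_n\leq e$ for all $n$, and fix a power of two $q>e$. Let $n$ be a large power of two. In \eqref{eq:f}, enlarge $H^+(N_n)$ to $\mathcal H=2k\,\R[C]\oplus\mathcal E_n$.

Then $f\wedge f$ is a map $U_0^+\to U_1^+$, where $U_0$ and $U_1$ are the complexifications of $V_0\oplus W$ and $V_1\oplus W\oplus\mathcal H$. Let $\alpha\in R(\Pin(2)\times C)$ be its degree in equivariant K-theory. By tom Dieck's character formula (see \cite{tD,Bry}), $\alpha(g)=0$ whenever $\dim U_0^g\neq\dim U_1^g$, while
\[\alpha(g)=\det(1-g\,|\,U_1)/\det(1-g\,|\,U_0)\quad\text{if }U_0^g=U_1^g=0.\]

Take $g=(z,\gamma)$ with $z\in S^1$ of infinite order. Then $V_i^g=0$ and $\mathcal H^g\neq0$, so $\alpha(g)=0$. Hence $\alpha$ vanishes on $S^1\times C$. The kernel of $R(\Pin(2))\to R(S^1)$ is $\Z(1-\epsilon)$, where $\epsilon$ is the sign character. So $\alpha=(1-\epsilon)\otimes\alpha_0$ for some $\alpha_0\in R(C)$, and $\alpha(j,\gamma)=2\alpha_0(\gamma)$.

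The element $(j,1)$ fixes no nonzero vector, so
\[2\alpha_0(1)=2^{\dim\mathcal H}/2^{2kn}=2^{\dim\mathcal E_n}.\]

Now let $C'\subset C$ have index $q$. Take $g=(j,\gamma)$, where $\gamma\in C'$ has order $o>1$. The real dimension $\dim V_0^g-\dim V_1^g$ is $0$ if $o=2$ and is $4kn/o$ otherwise. The space $\mathcal H^g$ is the $(-1)$-eigenspace of $\gamma$, and $n/o\geq q>e$. Thus
\[0<2kn/o\leq\dim\mathcal H^g\leq2kn/o+e<4kn/o.\]
It follows that $\alpha_0(\gamma)=0$.

So $\alpha_0|_{C'}$ is a multiple of the regular representation, and $n/q$ divides $\alpha_0(1)$. Since $0<\alpha_0(1)\leq2^e$, this is impossible for large $n$.
\end{proof}

\subsection{Seiberg--Witten invariants and Alexander modules}

Our second result uses the integrality of K-theory in the manner of \cite{BF}; see also \cite{KKNY}.

\begin{proposition}\label{prop:SW}
Suppose $X$ is smooth, with $b^+(X)>1$ and a nonzero Seiberg--Witten invariant. Let $G$ be the group of a smooth nullhomologous 2-link $L\subset X$ with $m$ components. Then $r(G,\phi)\geq m-1$ for every epimorphism $\phi\colon G\to\Z$.
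\end{proposition}

\begin{proof}
Choose a spin$^c$ structure on $X$ with Seiberg--Witten invariant $s\neq0$ and Dirac index $a$. The dimension $2a-1-b^+(X)$ of its moduli space is even and nonnegative. So $b^+(X)=2c+1$ with $1\leq c<a$.

Let $M=M_L$. By the surgery formula \cite[Proposition 2.2]{OSz}, $M$ has a spin$^c$ structure of the same Dirac index whose invariant, evaluated on $U^{a-c-1}$ times the product of the $m$ meridians, is $\pm s$. This is the invariant computed by the monopole map of $M$ over one point of the Picard torus.

Suppose $r(G,\phi)\leq m-2$, so that $\beta(M,\phi)\leq2c$. Choose a prime $p>\max(3,a,|s|)$ such that no nontrivial $p^2$-th root of unity is exceptional, and set $n=p^2$. By Lemma~\ref{lem:beta} we may enlarge $H^+(M_n)$ in \eqref{eq:f} to $\R\oplus\mathcal H$, where $\mathcal H=c\,\C[C]$, without changing its $C$-fixed subspace. We also arrange that $W$ is complex.

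By (M1), the preimage under $f$ of a small ball about $1\in\R$ lies in $(V_0\setminus0)\times W=S(V_0)\times\R\times W$. Pulling back the Thom class of this ball and applying the Thom isomorphism gives
\[\Theta\in K_{S^1\times C}(S(V_0))=R(C)[z^{\pm1}]/(\lambda_{-1}V_0),\]
where $z$ is the standard character of $S^1$. Write $\Theta_\gamma$ for the result of evaluating characters of $C$ at $\gamma$.

First take $\gamma=1$, and let $v=\dim_\C V_1$. The same construction in ordinary cohomology gives an integer multiple of $x^{v+cn}\in H^*(\mathbb P(V_0))$, where $x$ is the generator. Comparing the two Thom classes by the Chern character $z\mapsto e^x$, we find an integer $s'$ with
\begin{equation}\label{eq:one}
\Theta_1\equiv s'\,(1-z)^v(\log z)^{cn}\pmod{(1-z)^{v+an}}.
\end{equation}

Next let $\gamma$ generate $C$, and put $P_i(z)=\det(1-z\gamma\,|\,V_i)$. Then $P_0=P_1\cdot(1-z^n)^a$. For $\lambda^n=1$, restrict to the fixed points of $g=(\lambda^{-1},\gamma)$. By (M3), the computation above applies to $f^g$, with $\pm s$ in place of $s'$. It gives the class $\pm s(1-\lambda z)^{\dim V_1^g}(\log\lambda z)^c$, with a sign independent of $\lambda$.

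To obtain the restriction of $\Theta_\gamma$, we multiply this by the Euler classes of the normal directions in the target and divide by those in the source. The contributions of $W$ are nonzero and cancel. That of $\mathcal H$ is $\prod_{\omega^n=1,\,\omega\neq1}(1-\omega)^c=n^c$, and that of $V_1$ supplies the remaining factors of $P_1$. Therefore
\[\Theta_\gamma\equiv\pm s\,P_1(z)\,(n\log\lambda z)^c\pmod{(1-\lambda z)^{\dim V_1^g+a}}.\]
Let $\ell(y)$ be the Taylor polynomial of degree $a-1$ of $(\log y)^c$ at $y=1$. Its coefficients are $p$-integral because $p>a$. Since $n\log\lambda z=\log z^n$ near $z=\lambda^{-1}$, the Chinese remainder theorem gives
\begin{equation}\label{eq:gen}
\Theta_\gamma\equiv\pm s\,P_1(z)\,\ell(z^n)\pmod{P_0}.
\end{equation}

Let $\zeta$ be a primitive $n$-th root of unity. Both sides of \eqref{eq:gen} have coefficients in $\Z_{(p)}[\zeta]$, and the leading coefficient of $P_0$ is a unit. We may therefore reduce modulo the prime $1-\zeta$. Then $\Theta_\gamma$ becomes $\Theta_1$, and $z^n-1$ becomes $(z-1)^n$. Comparing coefficients of $(1-z)^{v+cn}$ with \eqref{eq:one} shows that $s'\equiv\pm s\not\equiv0\pmod p$.

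Since $\Theta_1$ has integer coefficients and $a>c$, it follows from \eqref{eq:one} that $(\log(1+y)/y)^{cn}$ has $p$-integral coefficients in all degrees below $n$. Modulo $y^{3p-2}$ we can write
\[\log(1+y)/y=u_0+p^{-1}y^{p-1}u_1,\]
where $u_0$ and $u_1$ are $p$-integral with constant term $1$. Expand the $cp^2$-th power by the binomial theorem. The terms with at most two factors $p^{-1}$ are $p$-integral, and those with four or more vanish modulo $y^{3p-2}$. The remaining term is $\binom{cp^2}{3}p^{-3}y^{3p-3}$, which is not $p$-integral. As $3p-3<n$, this is a contradiction.
\end{proof}

\section{Slicing links with vanishing Milnor invariants}\label{sec:slicing}

As in Cochran's work on links in $S^4$ \cite{Coc}, we map the link group to a group with no higher homology and then do surgery on a bordism. The group is the image of $G$ in $\widehat G$.

\subsection{The image in the pro-2 completion}

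\begin{proposition}\label{prop:group}
Let $P$ be a finitely generated group with $H_1(P)\cong\Z^m$, where $m\geq1$. Suppose $\widehat P$ is a free pro-2 group and $P\to\widehat P$ is injective. Then $P$ is finitely presented and $H_j(P)=0$ for all $j\geq2$.
\end{proposition}

This is a statement of the kind predicted by Baumslag's Parafree Conjecture; see \cite{FLS}. We prove it by showing that $P$ is virtually free-by-cyclic. Kielak--Linton \cite{KL} and Fisher \cite{Fis} used Kielak's theorem to reach that conclusion for certain groups assumed to have cohomological dimension two. We have no such assumption, so we give a full argument.

Call a subgroup $U\subset P$ \emph{open} if it contains some $P^{(i)}$. Then $\widehat U$ is an open subgroup of $\widehat P$, so $H_1(U)\otimes\Z_2$ is free of rank $(m-1)[P:U]+1$. In particular $H_1(P^{(i)})$ has no 2-torsion. So the chain $P^{(i)}$ shows that $P$ is residually finite rationally solvable (RFRS), and the following results apply.

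\begin{enumerate}[label=(G\arabic*)]
\item For each subgroup $U\subset P$, the Linnell ring $\D_U\supset\Q U$ is a division ring, and $\D_U\subset\D_{U'}$ when $U\subset U'$. If the index is finite, then $\D_{U'}=\D_U\otimes_U\Q U'$. If $U'=U\rtimes\langle t\rangle$, then $\D_{U'}$ is the Ore field of fractions of the twisted polynomial ring $\D_U[t^{\pm1}]$. See \cite{Sch}, \cite[Chapter 10]{Luc02} and \cite{Kie}.
\item If $U$ is open and $A$ is a finitely presented $\Z U$-module, then $\dim(\D_U\otimes_UA)$ is the limit of $\dim(\Q\otimes_{P^{(i)}}A)/[U:P^{(i)}]$ \cite{Luc94}.
\item Let $J$ be a square matrix over $\Q P$ which is invertible over $\D_P$. Then there is a finite-index subgroup $H=N\rtimes\langle t\rangle$ of $P$ with $R^\pm\otimes_H\coker J=0$. Here $R^\pm=\Q N((t^{\pm1}))$ are the two Novikov rings. This is \cite[Theorem 5.2]{Kie} for a two-term complex; see also \cite[Theorem 7.1]{OS}.
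\end{enumerate}

\begin{lemma}\label{lem:basis}
Let $U\subset P$ be open.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every finitely generated $\Z U$-module $A$ satisfies $\dim(\D_U\otimes_UA)\leq\dim(\F_2\otimes_UA)$.
\item If $u_1,\dots,u_l\in U$ give a basis of $H_1(U;\F_2)$, then the elements $1\otimes(u_j-1)$ form a basis of $\D_U\otimes_UI_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By keeping finitely many relations, we find a finitely presented module $A'\twoheadrightarrow A$ with the same dimensions as $A$ over $\D_U$ and $\F_2$. The ring $\F_2[U/P^{(i)}]$ is local, so Nakayama's lemma gives
\[\dim(\Q\otimes_{P^{(i)}}A)\leq\dim(\Q\otimes_{P^{(i)}}A')\leq\dim(\F_2\otimes_{P^{(i)}}A')\leq[U:P^{(i)}]\dim(\F_2\otimes_UA).\]
The last inequality and (G2) prove (a).

Applying (a) to $I_U/\sum_j\Z U(u_j-1)$ shows that the elements in (b) span. On the other hand,
\[\dim(\Q\otimes_{P^{(i)}}I_U)=b_1(P^{(i)})+[U:P^{(i)}]-1=l\,[U:P^{(i)}].\]
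So the first inequality above, with $A=I_U$, and (G2) give $\dim(\D_U\otimes_UI_U)\geq l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Let $I=\Q\otimes I_P$ and $E=(\Q P)^m$. Choose $u_1,\dots,u_m\in P$ giving a basis of $H_1(P)$, and let $\iota\colon E\to I$ send the standard basis to the $u_j-1$. By Lemma~\ref{lem:basis}, $\D_P\otimes\iota$ is an isomorphism. Hence $\coker\iota$ is a quotient of $\coker J$ for some $J$ as in (G3). Let $H=N\rtimes\langle t\rangle$ be the resulting subgroup, so that $R^\pm\otimes_H\iota$ is onto.

Both $R^\pm$ and $\D_H$ lie in the division ring $\mathcal K^\pm=\D_N((t^{\pm1}))$. By (G1), $\mathcal K^\pm\otimes_H\iota$ is an isomorphism. Since $E$ is free over $\Q H$, it follows that $R^\pm\otimes_H\iota$ is injective as well. Inverting it gives $\Q H$-linear maps
\[c^\pm\colon I\to R^\pm\otimes_HE\]
such that $c^\pm\iota$ is the inclusion of $E$. Fix a $\Q H$-basis of $E$ and decompose $E=\bigoplus_{j\in\Z}E_j$ by degree in $t$. Each $E_j$ is a free $\Q N$-module. An element of $R^+\otimes_HE$ is a series $\sum e_j$ with $j$ bounded below, and for $R^-$ it is bounded above.

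\emph{Step 1: $N$ is locally free.}
The group $P$ is torsion-free. By the theorems of Grushko and Stallings \cite{Sta68}, it suffices to show that $N$ has no finitely generated one-ended subgroup. Suppose $B$ is one. Then $H^1(B;E_j)=0$ for all $j$.

The crossed homomorphism $b\mapsto c^+(b-1)$ is thus principal in each degree. It vanishes in sufficiently negative degrees because $B$ is finitely generated. So $c^+(b-1)=(b-1)v$ for some $v\in R^+\otimes_HE$ and all $b\in B$. Consequently, for all $b,b'\in B\setminus\{1\}$,
\begin{equation}\label{eq:rigid}
(b-1)^{-1}\otimes(b-1)=(b'-1)^{-1}\otimes(b'-1)
\end{equation}
in $\mathcal K^+\otimes_HI$.

Let $U\supset B$ be open in $P$. Since $I_U$ is a direct summand of the $\Z U$-module $I_P$, (G1) gives injections
\[\D_U\otimes_UI_U\hookrightarrow\D_U\otimes_UI=\D_P\otimes_PI=\D_H\otimes_HI\hookrightarrow\mathcal K^+\otimes_HI.\]
So \eqref{eq:rigid} holds in $\D_U\otimes_UI_U$. By Lemma~\ref{lem:basis}(b), the image of $B$ in $H_1(U;\F_2)$ has dimension at most one. Taking $U=BP^{(i)}$ shows that each finite 2-group $BP^{(i)}/P^{(i)}$ is cyclic. Thus the closure $\overline B\subset\widehat P$ is procyclic.

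Choose $i$ with $B\subset P^{(i)}$ and $B\not\subset P^{(i+1)}$. Then $\overline B$ maps nontrivially, and hence injectively, to the free $\Z_2$-module $H_1(P^{(i)})\otimes\Z_2$. So $B$ embeds in the lattice $H_1(P^{(i)})/\text{torsion}$ as a subgroup of rank one. This gives $B\cong\Z$, which has two ends, a contradiction.

\emph{Step 2: $N$ is free.}
For $y\in I$, let $\rho(y)$ be the sum of the terms of $c^+(y)$ of negative degree and the terms of $c^-(y)$ of nonnegative degree. This is a finite sum. The map $\rho\colon I\to E$ is $\Q N$-linear and $\rho\iota=\mathrm{id}$. So $I\cong E\oplus\coker\iota$ as $\Q N$-modules.

Let $y_1,\dots,y_q$ generate $\coker\iota$ over $\Q H$. Since $R^+\otimes_H\coker\iota=0$, each standard basis vector of $(R^+)^q$ is an $R^+$-linear combination of relations. Truncating the series involved expresses each $y_i$ as a $\Q N$-linear combination of elements $t^jy_{i'}$ with $j>0$. Using $R^-$ gives similar expressions with $j<0$. Hence $\coker\iota$ is finitely generated over $\Q N$.

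As a $\Q N$-module, $I$ is the sum of $\Q\otimes I_N$ and a free module, so it is flat by Step 1. Thus $\coker\iota$ is finitely generated and flat over the subring $\Q N$ of a division ring. Such a module is projective. Indeed, write it as $(\Q N)^l/K$ and choose finitely many elements of $K$ spanning $\D_NK$. By flatness some homomorphism $(\Q N)^l\to K$ fixes these elements, and it then fixes all of $K$.

It follows that $\Q\otimes I_N$ is projective. By Dunwoody's theorem \cite{Dun}, the torsion-free group $N$ is free.

\emph{Step 3: homology.}
Finitely generated free-by-cyclic groups are finitely presented \cite{FH}, so $H$ and $P$ are finitely presented. The group $H$ has cohomological dimension at most two. By Serre's theorem so does $P$, and therefore $H_j(P)=0$ for $j\geq3$. Moreover, there is an exact sequence
\[0\to A\to(\Z P)^l\to I_P\to0\]
with $A$ finitely generated and projective.

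By Shapiro's lemma and the flatness of Ore localization,
\[H_2(P;\D_P)=H_2(H;\D_H)=\D_H\otimes_{\D_N[t^{\pm1}]}H_2(N;\D_N)=0.\]
So $\dim(\D_P\otimes_PA)=l-m$. Applying Lemma~\ref{lem:basis}(a) to $A$ and to a complement of $A$ in a finitely generated free module gives $\dim(\F_2\otimes_PA)=l-m$. Hence $\Z\otimes_PA\cong\Z^{l-m}$. The exact sequence
\[0\to H_2(P)\to\Z\otimes_PA\to\Z^l\to\Z^m\to0\]
now shows that $H_2(P)=0$.
\end{proof}

\subsection{Constructing the slice balls}

\begin{proposition}\label{prop:slice}
A nullhomologous 2-link $L\subset X$ with vanishing Milnor invariants is slice.
\end{proposition}

\begin{proof}
Write $M=M_L$ and $Y=Y_L$, and let $P$ be the image of $G$ in $\widehat G\cong\widehat F$. Then $\widehat P=\widehat G$ and $H_1(P)=H_1(G)=\Z^m$. By Proposition~\ref{prop:group}, $P$ is finitely presented, and the meridians define a homology equivalence $\bigvee^mS^1\to BP$.

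Let $K=K(H_2(X),2)$, a product of copies of $\CP^\infty$, and let $g\colon Y\to K$ induce the identification $H_2(Y)=H_2(X)$. Choose a complex line bundle $\xi$ over $K$ such that $w=w_2(\xi)$ pulls back to $w_2(Y)$. Fix a spin structure on $TY\oplus g^*\xi$.

For a space $B$, let $h_*(B)$ be the bordism group of topological manifolds with a map to $B\times K$ and a spin structure on the sum of the tangent bundle and the pullback of $\xi$. This is a homology theory in $B$.

We claim that $h_3(\mathrm{pt})=0$. In the Atiyah--Hirzebruch spectral sequence, the only nonzero term of total degree three is $H_2(K;\F_2)$. The differentials $d_2$ leaving and entering this term are dual to the maps
\[H^0(K;\F_2)\to H^2(K;\F_2)\to H^4(K;\F_2)\]
given by $1\mapsto w$ and $x\mapsto x^2+wx$; see \cite{Tei}. This sequence is exact because $H^*(K;\F_2)$ is a polynomial ring, which proves the claim.

Therefore $h_4(BP)\cong h_4(\mathrm{pt})\oplus h_3(\mathrm{pt})^m=h_4(\mathrm{pt})$. As $Y$ shows that $[M]=[X]$ in $h_4(\mathrm{pt})$, there is a connected bordism $W$ over $BP\times K$ from $X$ to $M$. Since $P$ is finitely presented, surgery on finitely many circles makes $\pi_1(W)\cong P$.

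Let $Z=W\cup_MY$. Its boundary consists of copies $X_0\subset W$ and $X_1\subset Y$ of $X$. We obtain $Z$ from $W$ by attaching 2-handles along meridians which normally generate $P$ and form a basis of $H_1(W)$. So $Z$ is simply-connected and $H_2(W)\cong H_2(Z)$. Put
\[A=\ker(H_2(Z)\to H_2(K)).\]
For $i=0,1$ we have $H_2(Z)=A\oplus H_2(X_i)$, so $A\cong H_2(Z,X_i)$.

We kill $A$ by the method of Kervaire--Milnor \cite{KM}, doing all surgeries inside $W$. Since $H_2(P)=0$, each $a\in A$ is represented by an embedded sphere $S$ in the interior of $W$. Its normal bundle is trivial because $a$ maps to zero in $H_2(K)$. Surgery on $S$ preserves $\pi_1(W)$ and the bordism structure.

Denote the new manifold and kernel by $Z'$ and $A'$, and let $a'\in A'$ be the class of the meridian sphere of $S$. Then $A/\langle a\rangle\cong A'/\langle a'\rangle$. We use two moves.

First, suppose $a$ generates an infinite cyclic summand of $A\cong H_2(Z,X_0)$. By duality, some class in $H_3(Z,X_1)$ has intersection number one with $S$. Then $a'$ vanishes in $H_2(Z\setminus\nu S,X_1)$, and so $A'\cong A/\langle a\rangle$. This move removes the free part of $A$ without changing its torsion.

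Second, suppose $A$ is finite and $a\neq0$. The kernel of $H_2(\partial\nu S;\Q)\to H_2(Z\setminus\nu S;\Q)$ contains $a+ta'$ for some $t\in\Q$. This kernel is isotropic for the intersection form of $\partial\nu S=S^2\times S^2$, so it is exactly $\Q a$. Hence $a'$ has infinite order in $A'$. The torsion subgroup of $A'$ then embeds in $A/\langle a\rangle$, and so is smaller than $A$.

After finitely many moves, $A=0$. By duality $Z$ is then a simply-connected h-cobordism. By Freedman's theorem \cite{FQ}, it is homeomorphic to $X\times[0,1]$ relative to $X_1$. The cocores of the 2-handles of $Y$ are disjoint locally flat 3-balls in $Z$ bounded by $L$.
\end{proof}

\section{Non-slice links and proofs of the theorems}\label{sec:proofs}

\subsection{Non-slice links near a sphere of square zero}

Let $S\subset X$ be a locally flat sphere with $S\cdot S=0$ whose homology class is nonzero, of divisibility $d$. In the free group $F$ of rank two, put $w_1=[x_1,x_2]$ and $w_{k+1}=[x_1,w_k]$.

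Take the 2-component unlink in $S^4$ and a smooth circle in its complement representing $w_k$. The exterior of this circle in $S^4$ is $D^2\times S^2$, which we identify with $\nu S$. Let $L_k\subset X$ be the image of the unlink. It is smooth if $S$ is.

\begin{proposition}\label{prop:examples}
The links $L_k$ are nullhomologous, non-slice and pairwise non-concordant. If $G$ is the group of a link concordant to $L_k$, then $r(G,\phi)=0$, where $\phi$ sends the two meridians to $1$ and $0$.
\end{proposition}

\begin{proof}
The group of $L_k$ is obtained from $F*\pi_1(E_S)$ by identifying $w_k$ with a meridian of $S$. This meridian generates $H_1(E_S)\cong\Z/d$, so every nilpotent quotient of $\pi_1(E_S)$ is cyclic. Hence the natural map from the group of $L_k$ onto
\[\Gamma=\langle x_1,x_2\mid w_k^d\rangle\]
induces isomorphisms on all lower central quotients. In particular, the meridians form a basis of $H_1(E_{L_k})\cong\Z^2$, which means that $L_k$ is nullhomologous.

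Since $w_k^d\in F_{k+1}\setminus F_{k+2}$, we have $\Gamma/\Gamma_n\cong F/F_n$ exactly when $n\leq k+1$. So $L_k$ is not slice, and its concordance class determines $k$.

Under $x_1\mapsto t$ and $x_2\mapsto1$, the Fox derivative $\partial w_k^d/\partial x_2$ becomes $d(t-1)^k$ up to a unit. Thus $H_1(\Gamma;\C_\omega)=0$ for all $\omega\neq1$, and $\phi^{-1}(2^j\Z)\subset\Gamma$ has $b_1=2$ for every $j$. These Betti numbers are determined by the pro-2 completion, so the same holds for $G$. Therefore $r(G,\phi)=0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
One direction was recalled in Section~\ref{subsec:Milnor}, and the other is Proposition~\ref{prop:slice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
If $X$ is definite, orient it so that $b^+(X)=0$. A nonzero Milnor invariant would give $\beta(N,\phi)<0$ in Proposition~\ref{prop:deficit}, contrary to Lemma~\ref{lem:beta}. So (1) follows from Theorem~\ref{thm:complete}.

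If $X$ is indefinite, there is a primitive class $\alpha\in H_2(X)$ with $\alpha\cdot\alpha=0$. By Lee--Wilczy\'nski \cite{LW}, a nonzero class $x$ of divisibility $d$ is represented by a locally flat sphere provided that
\[b_2(X)\geq\max_{0\leq j<d}\bigl|\sigma(X)-2j(d-j)\,x\cdot x/d^2\bigr|\]
and, when $x$ is characteristic, that $\mathrm{ks}(X)\equiv(\sigma(X)-x\cdot x)/8\pmod2$.

For $x=2\alpha$ the inequality reads $b_2(X)\geq|\sigma(X)|$, which always holds. This class is characteristic only if $X$ is spin, and then $\mathrm{ks}(X)\equiv\sigma(X)/8\pmod 2$. So a sphere $S$ as above exists, and Proposition~\ref{prop:examples} proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Orient $X$ so that $\sigma(X)=-16$ and $b^+(X)=3$. Suppose a smooth nullhomologous 2-link in $X$ has a nonzero Milnor invariant. Proposition~\ref{prop:deficit} gives a smooth spin 4-manifold $N$ with $\sigma(N)=-16d$ and $\beta(N,\phi)\leq2d$. This contradicts Proposition~\ref{prop:108}. So the link is slice by Theorem~\ref{thm:complete}, and smoothly slice by \cite{DP}.
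\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SW}]
A smooth link concordant to $L_k$ would have $r(G,\phi)=0$ by Proposition~\ref{prop:examples}, and $r(G,\phi)\geq1$ by Proposition~\ref{prop:SW}.
\end{proof}

The second part of Question~\ref{q:main} is not settled here for every smooth $X$. Smooth non-slice links exist whenever $X$ contains a smooth homologically essential sphere of square zero, for instance when $X$ has an $S^2\times S^2$ or $\CP^2\#\overline{\CP}{}^2$ summand. They do not exist when $X$ is definite or homeomorphic to K3.

For connected sums of K3 surfaces, the question is tied to the $11/8$ conjecture. Suppose $X$ is smooth and spin with $\sigma(X)=-16k<0$ and $b^+(X)=3k$, and suppose it contains a smooth non-slice nullhomologous 2-link. By Theorem~\ref{thm:complete}, Proposition~\ref{prop:deficit} and Lemma~\ref{lem:beta}, there are smooth spin 4-manifolds $N_n$ with
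\[\sigma(N_n)=-16kdn\quad\text{and}\quad b^+(N_n)\leq(3k-1)dn+O(1).\]
For large $n$ these would violate the $11/8$ conjecture, as stated for arbitrary fundamental groups.

Finally, Proposition~\ref{prop:SW} controls only the abelian covers of $M_L$, whereas Proposition~\ref{prop:deficit} may require a non-abelian one. We leave the following open.

\begin{question}
Suppose $X$ is smooth, with $b^+(X)>1$ and a nonzero Seiberg--Witten invariant. Is every smooth nullhomologous 2-link in $X$ slice?
\end{question}

\end{document}
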